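\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ind}{\operatorname{ind}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Circle actions on the 5-sphere]{Circle actions on the $5$-sphere and symplectic rational homology planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Montgomery--Yang conjecture asserts that a pseudofree circle action on $S^5$ has at most three exceptional orbits. We prove it for every action which preserves a complex structure on the normal bundle of its orbits, and in particular for periodic Reeb flows. Correspondingly, a symplectic, or merely almost complex, $4$-orbifold with the rational homology of $\CP^2$, isolated cyclic singularities and simply connected regular locus has at most three singular points. With no assumption on the fundamental group, all but at most five of the singular points are Wahl singularities. Both bounds are sharp. The orbifold Bogomolov--Miyaoka--Yau inequality, which is not known for symplectic orbifolds, is replaced by gauge theory on definite orbifolds and manifolds.
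\end{abstract}
\maketitle

\section{Introduction: conjecture and main results}

By a classical theorem of Seifert \cite{Se}, a smooth circle action on $S^3$ without fixed points is linear. Hence at most two of its orbits are exceptional, that is, have nontrivial isotropy. An effective action without fixed points is called \emph{pseudofree} if it has only finitely many exceptional orbits. A linear pseudofree action on $S^{2k-1}$ has at most $k$ of them. Montgomery and Yang \cite{MY} discovered that no such bound holds for smooth actions on homotopy $7$-spheres. In dimension five the orbit space is $4$-dimensional, the constructions of surgery theory are unavailable, and the following has remained open (see \cite{FS1,FS2,Ko}).

\begin{conj}[Montgomery--Yang]\label{conj}
A smooth pseudofree circle action on $S^5$ has at most three exceptional orbits.
\end{conj}

Call a closed oriented $4$-orbifold $X$ a \emph{rational homology plane} if it has the Betti numbers of $\CP^2$, and write $X^0$ for its regular locus. The orbit space of a pseudofree action on $S^5$ is a rational homology plane with isolated cyclic singularities and with $X^0$ simply connected. The singular points correspond to the exceptional orbits.

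Most of what is known concerns the case where $X$ is a projective surface. The isotropy groups $G_1,\dots,G_n$ of the singular points then satisfy
\begin{equation}\label{bmy}
\sum_{i=1}^n\Big(1-\frac1{|G_i|}\Big)\le 3,
\end{equation}
a form of the orbifold Bogomolov--Miyaoka--Yau inequality \cite{Mi,KM}. Starting from \eqref{bmy}, Hwang and Keum \cite{HK1} proved that $n\le5$. Koll\'ar \cite{Ko} conjectured that $n\le 3$ when $X^0$ is simply connected. Hwang and Keum confirmed this when some $G_i$ is not cyclic, when $X$ is not rational, and when $-K_X$ is ample \cite{HK2,HK3}. Jo, Park and Park \cite{JPP} excluded many further cases by means of Donaldson's theorem and Heegaard Floer theory. We also recall an announcement by the same authors of a complete solution for projective surfaces, in which Donaldson's theorem and the canonical $Spin^c$ structure are combined with \eqref{bmy}. We claim no priority for the projective case, or for the idea of using these two tools together.

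The symplectic category lies between the projective and the smooth. In his work on $s$-cobordisms of elliptic $3$-manifolds, Chen \cite{C} extended the theory of Gromov and Taubes to $4$-orbifolds, and he suggested that such methods should help to decide which orbifolds are quotients of $S^5$ \cite[Remark 1.8]{C}. The difficulty is that \eqref{bmy} is not known for symplectic orbifolds. To our knowledge, no general bound on $n$ has been available for them.

In this paper we prove Conjecture \ref{conj} in the symplectic category. It turns out that only an almost complex structure is needed. Say that a circle action without fixed points on a $5$-manifold is \emph{transversely almost complex} if the rank $4$ bundle normal to the orbits has an invariant complex structure. This holds whenever the action is the Reeb flow of a contact form, and so for all quasi-regular K-contact and Sasakian manifolds. The following is our main result.

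\begin{thm}\label{main}
Let $M$ be a closed connected $5$-manifold with $H_1(M;\Z)=0$ and $H_2(M;\Q)=0$. Consider an effective, transversely almost complex circle action on $M$ without fixed points, and let $M^0$ be the union of its free orbits. Then
\[
\chi(M^0/S^1)\ge0 .
\]
In particular, if the action is pseudofree, it has at most three exceptional orbits.
\end{thm}

There is a version for orbifolds which allows non-cyclic singularities.

\begin{thm}\label{three}
Let $X$ be an almost complex rational homology plane with isolated singularities and $H_1(X^0;\Z)=0$. Let $G_1,\dots,G_n$ be the isotropy groups of the singular points, and put $h=\prod_i|G_i^{ab}|$. If $|G_i|<4h$ for every $i$, then at most three of the $G_i$ have nontrivial abelianization. In particular, if all the $G_i$ are cyclic, then $n\le3$.
\end{thm}

Next we drop the hypothesis on $H_1(X^0;\Z)$. A singular point has type $\frac1a(1,q)$ if it is modelled on the quotient of $\C^2$ by $\Z/a$ acting with weights $(1,q)$. It is a \emph{Wahl singularity} if it has type $\frac1{p^2}(1,pk-1)$ with $p\ge2$ and $\gcd(p,k)=1$. Such a singularity has a smoothing whose Milnor fibre $B_{p,k}$ is a rational homology ball.

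\begin{thm}\label{five}
Let $X$ be an almost complex rational homology plane with isolated cyclic singularities. After at most five singular points are set aside, the remaining ones are Wahl singularities. If these have orders $p_1^2,\dots,p_s^2$, then $H_1(X^0;\Z)$ has a subgroup isomorphic to $\Z/p_1\oplus\dots\oplus\Z/p_s$.
\end{thm}

Evans and Smith \cite{ES} proved, using pseudoholomorphic curves, that at most three of the balls $B_{p,k}$ embed disjointly and symplectically in $\CP^2$. Theorem \ref{three} shows that this bound holds in much greater generality.

\begin{cor}\label{balls}
Let $(V,J)$ be a closed almost complex $4$-manifold with the integral homology of $\CP^2$. Then $V$ contains at most three disjoint balls $B_{p_i,k_i}$ on which $J$ is homotopic to the complex structure of the Milnor fibre.
\end{cor}

\begin{re}
(1) Linear actions on $S^5$ show that the number three is sharp. The number five is sharp because there is a projective rational homology plane with singularities $3A_1+2A_3$ \cite{HK1}.

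(2) The inequality $|G_i|<4h$ in Theorem \ref{three} cannot be weakened to $|G_i|\le4h$. Let $G\subset U(2)$ be the product of the binary icosahedral group with a scalar group of order $m>1$ prime to $30$. The model orbifold of \cite{C} is $B^4/G$ with the Seifert fibres of its boundary collapsed. It has four singular points, of orders $2,3,5$ and $120m$, and the fundamental group of its regular locus is $A_5$. Here $h=30m$, so $|G|=4h$.

(3) The Wahl points in Theorem \ref{five} cannot be bounded in the almost complex category. In $\CP^2\#n\overline{\CP}{}^2$, take a conic in each of the last $n$ summands. These are disjoint spheres of square $-4$, in the classes $2E_i$. The characteristic class $K=-3H-\sum E_i$ satisfies $K^2=2\chi+3\sigma$ and $K\cdot2E_i=2$. So it is the canonical class of an almost complex structure which is standard near the spheres. Contracting them gives $n$ points of type $\frac14(1,1)$.

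(4) We do not prove Conjecture \ref{conj} for all smooth actions. Remark \ref{defect} records what our argument gives in that generality.
\end{re}

We now sketch the proof of Theorem \ref{main}. Let $X=M/S^1$, and let $L$ be the orbifold line bundle associated to $M\to X$. The de Rham operator twisted by $L$ is the sum of a self-dual and an anti-self-dual half, with indices $I^+(L)$ and $I^-(L)$. There are three steps.
\begin{itemize}
\item[(1)] The sum $I^+(L)+I^-(L)$ is the Euler characteristic of $M^0/S^1$. For a pseudofree action with $n$ exceptional orbits it equals $3-n$.
\item[(2)] With its orientation reversed, $X$ is negative definite, and $L$ carries a reducible instanton whose energy is too small for bubbling. The argument of Fintushel and Stern \cite{FS1} then gives $I^-(L)\ge0$.
\item[(3)] An almost complex structure expresses $I^+(L)$ as the sum of two Dirac indices. Both are nonnegative, by the Seiberg--Witten equations on the reversed orbifold.
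\end{itemize}
Theorem \ref{five} is proved differently. We replace the singular points by positive definite plumbings and apply Donaldson's theorem. The canonical class then produces a large family of characteristic vectors, each with exactly one coordinate equal to $\pm3$. The main point is that the position and sign of this coordinate can depend on at most four of the singular points.

Section 2 states the index identities and inequalities that we need. The results above are derived in Section 3, and the inequalities are proved in Section 4. Appendix A contains the index calculations, and Appendix B the lattice lemma behind Theorem \ref{five}.

\section{Index inequalities for definite $4$-orbifolds}

All orbifolds are closed, connected, oriented and effective, and all bundles are orbifold bundles. In this section the singular set may contain surfaces. We write $G_x$ for the isotropy group at $x\in X$, and $\overline X$ for $X$ with the opposite orientation. An almost complex orbifold is oriented by its almost complex structure.

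Let $L$ be a Hermitian line bundle on a Riemannian $4$-orbifold $X$, with a connection $A$. Put $L^2=c_1(L)^2[X]\in\Q$. Let $I^\pm(L)$ be the complex index of
\[
d_A+(d_A^\pm)^*:\ \Omega^0(L)\oplus\Omega^\pm(L)\longrightarrow\Omega^1(L).
\]
For the trivial bundle, $I^\pm=1-b_1+b^\pm$.

Choose a triangulation of $X$ for which the isotropy is constant along each open simplex. Define
\[
\chi(X,L)=\sum_\sigma(-1)^{\dim\sigma},
\]
where the sum runs over the simplices whose isotropy group acts trivially on the fibre of $L$.

If $X$ is almost complex, let $K$ be its canonical bundle. Let $D_L$ be the Dirac operator of the canonical $Spin^c$ structure twisted by $L$. The next lemma is proved in Appendix A.

\begin{lem}\label{index}
\begin{itemize}
\item[(1)] $I^+(L)+I^-(L)=\chi(X,L)$.
\item[(2)] If $X$ is almost complex, then $I^+(L)=\ind D_L+\ind D_{K\otimes L}$.
\item[(3)] If $X$ is almost complex, then $1-b_1+b^+$ is even. In particular, an almost complex rational homology plane has $b^+=1$ and $b^-=0$.
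\end{itemize}
\end{lem}

The gauge theory enters through the following theorem.

\begin{thm}\label{gauge}
Let $X$ be a $4$-orbifold with $b_1=b^-=0$.
\begin{itemize}
\item[(1)] The Dirac operator of every $Spin^c$ structure on $X$ has nonnegative index.
\item[(2)] Suppose that every real line bundle on $X$ is trivial, that every complex line bundle is a power of $L$, and that
\[
0<L^2<\frac4{|G_x|}\quad\text{for all }x\in X .
\]
Then $I^-(L)\ge0$.
\end{itemize}
\end{thm}

Neither part is new in substance. Part (1) is the Seiberg--Witten proof of Donaldson's theorem, carried out on an orbifold; compare \cite{FF}. Part (2) is a form of the theorem of Fintushel and Stern \cite{FS1}, whose invariant $R$ equals $-2I^-(L)-1$. Since we need both parts in the presence of singular surfaces, we give proofs in Section 4.

\section{Proof of the main results}

Theorems \ref{main} and \ref{three} are special cases of one statement.

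\begin{prop}\label{key}
Let $X$ be an almost complex rational homology plane. Suppose that every real line bundle on $X$ is trivial, that every complex line bundle is a power of $L$, and that $0<|L^2|<4/|G_x|$ for all $x\in X$. Then $\chi(X,L)\ge0$.
\end{prop}

\begin{proof}
By Lemma \ref{index}(3) we have $b^-=0$, so $L^2>0$ and Theorem \ref{gauge} applies. By Lemma \ref{index}(1) and (2),
\[
\chi(X,L)=\ind D_L+\ind D_{K\otimes L}+I^-(L).
\]
The first two terms are nonnegative by Theorem \ref{gauge}(1), and the third by Theorem \ref{gauge}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The quotient $X=M/S^1$ is an almost complex orbifold. Put $L=M\times_{S^1}\C$ and $e=c_1(L)\in H^2_{S^1}(M;\Z)$. Bundles on $X$ are the same as equivariant bundles on $M$. So real line bundles are classified by $H^1_{S^1}(M;\Z/2)$, and complex line bundles by $H^2_{S^1}(M;\Z)$.

The hypotheses and Poincar\'e duality give
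\[
H^1(M;\Z/2)=H^1(M;\Z)=H^2(M;\Z)=H^4(M;\Z)=0 ,
\]
and show that $M$ is a rational homology sphere. Now apply the Gysin sequence
\[
H^{j-2}_{S^1}(M)\xrightarrow{\ e\ }H^j_{S^1}(M)\longrightarrow H^j(M)\longrightarrow H^{j-1}_{S^1}(M).
\]
It shows that $H^*(X;\Q)=\Q[e]/(e^3)$ and that $H^1_{S^1}(M;\Z/2)=0$. It also shows that $e$ generates $H^2_{S^1}(M;\Z)$, and hence that $e^2$ generates $H^4_{S^1}(M;\Z)$.

For $x\in X$, the orbit over $x$ has an equivariant Thom class in $H^4_{S^1}(M;\Z)$, whose value on $[X]$ is $1/|G_x|$. This class is an integer multiple of $e^2$. Therefore $0<|L^2|\le1/|G_x|$, and Proposition \ref{key} gives $\chi(X,L)\ge0$.

Every isotropy group acts faithfully on $L$. Thus $\chi(X,L)$ is the compactly supported Euler characteristic of the $4$-manifold $M^0/S^1$, which by Poincar\'e duality is its ordinary Euler characteristic. If there are only $n<\infty$ exceptional orbits, this number is $\chi(X)-n=3-n$.
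\end{proof}

\begin{re}\label{defect}
Consider an arbitrary smooth pseudofree action on $S^5$, and orient $X$ so that $b^-=0$. There is always a compatible almost complex structure $J$ on the complement of one regular point. Indeed, one exists near the singular points, and the obstruction to extending it lies in a group isomorphic to $H_1(X^0;\Z)=0$. The $Spin^c$ structure of $J$ extends over the missing point. In Lemma \ref{index}(2) one must now subtract $c_2(S^+)[X]$ from the right hand side, as the proof in Appendix A shows. Hence
\[
n\le3+c_2(S^+)[X]
\]
for every such $J$. The correction term is the obstruction to extending $J$ over the last point.
\end{re}

For the rest of this section the singularities are isolated. We replace $X^0$ by the compact manifold obtained from $X$ by deleting open cone neighbourhoods of the singular points. Homology has integer coefficients unless stated otherwise.

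\begin{proof}[Proof of Theorem \ref{three}]
We may assume $n\geq1$. A line bundle on $S^3/G_i$ comes from a unique character of $G_i$, and so it extends uniquely over the cone. Thus line bundles on $X$ correspond to line bundles on $X^0$.

Since $H_1(X^0)=0$, all real line bundles are trivial and $H^2(X^0)\cong\Z$. Let $e=c_1(L)$ be a generator. The group $H^2(X^0,\partial X^0)\cong H_2(X^0)$ has the same torsion as $H^3(X^0)\cong H_1(X^0,\partial X^0)$, which is free. So it is infinite cyclic, with a generator $u$. We have an exact sequence
\[
0\to H^2(X^0,\partial X^0)\to H^2(X^0)\to\bigoplus_i\operatorname{Hom}(G_i,U(1))\to H_1(X^0)=0 .
\]
The last nonzero group has order $h$, so $u$ maps to $\pm he$. By Poincar\'e duality $u\cup e=\pm1$, and therefore $|L^2|=1/h$.

The sequence also shows that the character of $G_i$ on $L$ generates $\operatorname{Hom}(G_i,U(1))$. So $G_i$ acts nontrivially on $L$ exactly when $G_i^{ab}\ne1$. Proposition \ref{key} now gives
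\[
0\le\chi(X,L)=3-\#\{i\mid G_i^{ab}\ne1\}.
\]
If all the $G_i$ are cyclic, then $|G_i|\le h$, so the hypothesis $|G_i|<4h$ is automatic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{balls}]
Write $B_i=B_{p_i,k_i}$. The group $H^2(B_i)\cong\Z/p_i$ is generated by the first Chern class \cite{ES}. So the restriction $H^2(V)\to H^2(B_i)$ is onto. Dually, for a prime $\ell$ dividing $p_i$, the generator of $H_2(V;\Z/\ell)$ is carried by $B_i$. This generator has nonzero square and the balls are disjoint, so the $p_i$ are pairwise coprime.

It follows that $H^2(V)\to\bigoplus H^2(B_i)$ is onto. Hence
\[
H_1\Big(V\setminus\bigcup B_i\Big)\cong H^3\Big(V,\bigcup B_i\Big)=0 .
\]
Replace each $B_i$ by a cone on its boundary. Near its boundary, the complex structure of a Milnor fibre is homotopic to that of the singularity. We therefore obtain an almost complex rational homology plane, to which Theorem \ref{three} applies.
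\end{proof}

We turn to Theorem \ref{five}. Label the singular points by $A=1,\dots,n$. After a homotopy, the almost complex structure is standard near each of them.

Fix one point, of type $\frac1a(1,q)$ with $0<q<a$, and omit the index $A$. Let $Y$ be its link, and let $R$ be the minimal resolution of the cone on $Y$. Let $r$ be the number of exceptional curves, and put
\[
\mu=K_R^2+r\in\Q .
\]
Write
\[
\frac a{a-q}=b_1-\cfrac1{b_2-\cfrac1{\ddots-\cfrac1{b_m}}}\,,\qquad b_j\ge2 .
\]
We use the standard compactification of $R$, as in \cite{L,NP}. This is a smooth projective rational surface $T=R\cup_YZ$. Here $Z$ is a regular neighbourhood of a chain of smooth rational curves $\ell,C_1,\dots,C_m$ with self-intersections $1,\,1-b_1,\,-b_2,\dots,-b_m$.

\begin{lem}\label{cap}
There is a simply connected positive definite $4$-manifold $W$ with $\partial W=Y$ which has the following properties.
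\begin{itemize}
\item[(1)] The lattice $\Lambda=H_2(W)$ has a basis $v_1,\dots,v_m$ with $v_j\cdot v_j=b_j$, $v_j\cdot v_{j+1}=-1$, and all other products zero.
\item[(2)] The canonical $Spin^c$ structure of $Y$ extends over $W$, and the negative $c$ of the first Chern class of the extension satisfies
\begin{equation}\label{adj}
c\cdot v_1=b_1,\qquad c\cdot v_j=b_j-2\quad(j\ge2).
\end{equation}
\item[(3)] $c^2=m+\mu$.
\end{itemize}
\end{lem}

\begin{proof}
Reverse the orientation of $Z$. Then $\ell$ becomes a sphere of square $-1$, and we let $W$ be the result of blowing it down. So $H_2(W)$ is the orthogonal complement of $\ell$, with basis $v_1=C_1-\ell$ and $v_j=C_j$ for $j\ge2$. This gives (1).

The complex structure of $Z$ induces a $Spin^c$ structure on $W$, for which $c$ is the restriction of $K_T$. By adjunction,
\[
K_T\cdot\ell=-3,\qquad K_T\cdot C_1=b_1-3,\qquad K_T\cdot C_j=b_j-2\quad(j\ge2).
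\]
This gives (2).

Since $Y$ is a rational homology sphere, $b_2(T)=r+m+1$. Hence $K_T^2=9-r-m$ and $K_Z^2=9-m-\mu$. The component of $K_Z$ along $\ell$ has square $9$. The orthogonal component therefore has square $-(m+\mu)$ in $Z$, and square $m+\mu$ after the orientation is reversed.
\end{proof}

Form the closed smooth manifold
\[
\widehat X=X^0\cup W_1\cup\dots\cup W_n .
\]
By Lemma \ref{index}(3) it is positive definite, of rank $N=1+\sum m_A$. Donaldson's theorem holds for any fundamental group \cite{D2}. So $H_2(\widehat X)/\text{torsion}$ is the standard lattice $\Z^N$. It contains the mutually orthogonal sublattices $\Lambda_A$, whose sum has corank one.

Glue the canonical $Spin^c$ structure of $X^0$ to those of Lemma \ref{cap}. The negative of the first Chern class gives a characteristic vector $c\in\Z^N$ which satisfies \eqref{adj} on each $\Lambda_A$.

To compute $c^2$, consider the almost complex manifold $X^0\cup R_1\cup\dots\cup R_n$. It has $b_1=0$, $b^+=1$ and $b^-=\sum r_A$. So its canonical class has square $2\chi+3\sigma=9-\sum r_A$, and it follows that $K_{X^0}^2=9-\sum\mu_A$. By Lemma \ref{cap}(3),
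\begin{equation}\label{square}
c^2=9-\sum\mu_A+\sum(m_A+\mu_A)=N+8 .
\end{equation}

Let $U_A\subset\{1,\dots,N\}$ be the set of coordinates which do not vanish identically on $\Lambda_A$. The next lemma is proved in Appendix B.

\begin{lem}\label{lattice}
Let $\Lambda_1,\dots,\Lambda_n\subset\Z^N$ be mutually orthogonal lattices with bases as in Lemma \ref{cap}(1). Let $c$ be a characteristic vector which satisfies \eqref{square} and satisfies \eqref{adj} on each $\Lambda_A$. Then, with at most four exceptions, every index $A$ has the following two properties:
\begin{itemize}
\item $U_A$ is disjoint from $U_B$ for all $B\ne A$;
\item $c_i=\pm1$ for all $i\in U_A$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Theorem \ref{five}]
Set aside the exceptions in Lemma \ref{lattice}. For each remaining $A$, the orthogonal complement of $\Lambda_A$ in $\R^{U_A}$ is orthogonal to every $\Lambda_B$. The sum of all the $\Lambda_B$ has corank one. So after setting aside at most one more index, we have $|U_A|=m_A$ for all the remaining $A$.

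Fix such an index and omit it from the notation. Then $\Lambda$ has finite index $p$ in $\Z^U$, and
\[
\Lambda\subset\Z^U\subset\Lambda^*,\qquad\Lambda^*/\Lambda=H^2(Y)\cong\Z/a .
\]
Hence $a=p^2$ and $p\ge2$.

The restriction of $c$ to $W$ is the projection of $c$ to $\Z^U$. This has two consequences. First, its entries are $\pm1$, so its square is $m$, and Lemma \ref{cap}(3) gives $\mu=0$. Second, $c|_Y$ lies in $\Z^U/\Lambda$, so it is killed by $p$. Now $c|_Y$ is the canonical bundle of the link, which is given by the character of weight $\pm(1+q)$. Thus $1+q=pk$ for some $k$.

Put $g=\gcd(p,k)$, $p=gp'$ and $k=gk'$. The singularity has type
\[
\frac1{dp'^2}(1,\,dp'k'-1),\qquad d=g^2,\qquad\gcd(p',k')=1 .
\]
This is a $T$-singularity, and for these $K_R^2+r=d-1$ (see \cite[\S3]{KSB}; the case $p'=1$ is $A_{d-1}$). Since $\mu=0$, we get $g=1$. So the point is a Wahl singularity.

Finally, consider the exact sequence
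\[
H^2(\widehat X)\longrightarrow\bigoplus_B\Lambda_B^*\longrightarrow H^3\Big(\widehat X,\bigcup W_B\Big)\cong H_1(X^0).
\]
The first map is the orthogonal projection from $\Z^N$. For each remaining index $A$, the set $U_A$ is disjoint from the other $U_B$. So the cokernel of the first map has the direct sum of the groups $\Lambda_A^*/\Z^{U_A}\cong\Z/p_A$ as a summand. This cokernel injects into $H_1(X^0)$.
\end{proof}

\section{Proof of the index inequalities}

Both parts of Theorem \ref{gauge} rest on the fact that a compact moduli space cannot have exactly one cone point. The argument goes back to \cite{D1,FS1}. We formulate it with abstract perturbations and mod $2$ coefficients, so that neither generic metrics nor orientations are needed.

\begin{lem}\label{cone}
Let $\Gamma$ be $U(1)$ or $SO(3)$, acting smoothly on a connected Hilbert manifold. Let $s$ be an equivariant Fredholm section of an equivariant Hilbert bundle over it. Assume the following.
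\begin{itemize}
\item[(a)] The zero set of $s$ is compact.
\item[(b)] $\Gamma$ acts freely on the zero set outside one orbit $O$, and the stabilizer of a point $o\in O$ is a circle $S$.
\item[(c)] On a slice at $o$, the derivative of $s$ has kernel $\C^p$ and cokernel $\C^q$, with $S$ acting on both with weight one.
\end{itemize}
Then $p\le q$.
\end{lem}

\begin{proof}
Suppose that $m=p-q\ge1$. By the equivariant implicit function theorem, the slice has coordinates $(z,y)\in\C^p\times H$ in which
\[
s(z,y)=(\phi(z,y),y)\in\C^q\times H,\qquad\phi(0)=0,\quad d\phi(0)=0 .
\]
Choose a linear surjection $F:\C^p\to\C^q$ and an invariant bump function $\beta$ of small support, equal to $1$ near $o$. Replace $\phi$ by $\phi+\beta Fz$, and extend this change by equivariance.

In the support of $\beta$, the new zero set is a closed bounded subset of $\{y=0\}=\C^p$. So it still satisfies (a) and (b). Near $o$ it meets the slice in an $S$-invariant submanifold tangent to $\ker F\cong\C^m$, and it is cut out transversely there.

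Away from $O$ we may pass to the quotient by $\Gamma$. The set of zeros at which transversality fails is compact. A small generic perturbation of finite rank, supported near this set, achieves transversality and preserves compactness. Now delete a small neighbourhood of $O$. We obtain a compact manifold $\mathcal N$ of dimension $2m-1$, with boundary $S^{2m-1}/S=\CP^{m-1}$.

The manifold $\mathcal N$ carries a principal $\Gamma$-bundle, whose restriction to the boundary is $S^{2m-1}\times_S\Gamma$. The associated real vector bundle, of rank $2$ or $3$, is on $\CP^{m-1}$ the Hopf line bundle plus a trivial summand. Hence $w_2^{m-1}[\partial\mathcal N]=1$. This is impossible, since $w_2$ extends over $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauge}(1)]
Regard the $Spin^c$ structure as one on $\overline X$, where $b_1=b^+=0$. This interchanges the two spinor bundles and so changes the sign of the index.

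Consider the Seiberg--Witten equations on $\overline X$, modulo the gauge transformations which are the identity at a regular base point. The residual group is $\Gamma=U(1)$. As on a manifold, the Weitzenb\"ock formula makes the space of solutions compact; see \cite[\S2]{C} or \cite{FF}. The group $\Gamma$ acts freely on the solutions with nonzero spinor.

Since $b_1=b^+=0$, there is exactly one solution with zero spinor. At that solution the linearization is the sum of an invertible operator on forms and the Dirac operator, and $\Gamma$ acts on spinors with weight one. By Lemma \ref{cone}, the Dirac index on $\overline X$ is at most zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauge}(2)]
Consider anti-self-dual connections on the $SO(3)$-bundle $E=L\oplus\R$ over $\overline X$. We divide by the automorphisms of $E$ which are the identity at a regular base point. The residual group is $\Gamma=SO(3)$. We verify the hypotheses of Lemma \ref{cone}.

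(a) Normalize the energy so that it equals $-p_1$ for an anti-self-dual connection. Our solutions then have energy $L^2$, the square being computed on $X$. Apply Uhlenbeck's theorem \cite[Chapter 4]{DK} in uniformizing charts. A sequence of solutions has a subsequence converging modulo gauge, unless the curvature concentrates at some point $x$.

In the latter case, rescaling in a chart centred at $x$ produces a non-flat instanton on $S^4$, which has energy at least $4$. The chart covers its image $|G_x|$ times. So the energy on $\overline X$ would be at least $4/|G_x|>L^2$, which is absurd.

(b) Suppose that a solution is preserved by a nontrivial automorphism. The automorphism is parallel, and its axis of rotation is a parallel real line subbundle of $E$. By hypothesis this subbundle is trivial. So the connection splits as $L'\oplus\R$, for a complex line bundle $L'$.

We have $c_1(L')^2=p_1(E)=c_1(L)^2\neq0$, and $L'$ is a power of $L$. Therefore $L'=L^{\pm1}$, and we may orient $L'$ so that $L'=L$. Since $b_1(\overline X)=b^+(\overline X)=0$, the bundle $L$ has exactly one anti-self-dual connection up to gauge. Thus there is exactly one orbit on which $\Gamma$ does not act freely. The curvature is nonzero, so its stabilizer is the circle of rotations of $L$.

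(c) At this connection the adjoint bundle is $\R\oplus L$, and the deformation complex splits accordingly. The summand $\R$ contributes nothing to $H^1$ or $H^2$. In terms of the orientation of $X$, the other summand is
\[
\Omega^0(L)\xrightarrow{\,d_A\,}\Omega^1(L)\xrightarrow{\,d_A^-\,}\Omega^-(L).
\]
It has $H^0=0$, because $L$ is not flat. Write $H^1=\C^p$ and $H^2=\C^q$, so that $I^-(L)=q-p$. The stabilizer acts on both with weight one.

Lemma \ref{cone} now gives $I^-(L)\ge0$.
\end{proof}

\section*{Appendix A: The index calculations}

\begin{proof}[Proof of Lemma \ref{index}]
(1) The operator $d_A+d_A^*:\Omega^{\rm even}(L)\to\Omega^{\rm odd}(L)$ is the sum of two operators, acting between eigenspaces of the signature involution. In dimension four this involution preserves the parity of the degree. The two summands have the same symbols as the operators which define $I^\pm(L)$. So the index of $d_A+d_A^*$ is $I^+(L)+I^-(L)$.

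Kawasaki's theorem \cite{Ka}, reviewed in \cite[Appendix A]{C}, expresses this index as a sum over the components $X_{(g)}$ of the space of pairs $(x,(g))$, where $(g)$ is a conjugacy class in $G_x$. For the de Rham symbol, the integrand on $X_{(g)}$ is the Euler class of $X_{(g)}$ times the equivariant Chern character of $L$. The Euler class has top degree, so only the constant term $\operatorname{tr}(g|L)$ of the Chern character contributes.

By the Gauss--Bonnet theorem for orbifolds \cite{Sa}, the integral of the Euler class is the alternating count of simplices, each weighted by the reciprocal of the order of its isotropy group. A simplex $\sigma$ of $X$ gives one simplex for each conjugacy class $(g)$ of $G_\sigma$, with isotropy the centralizer $Z(g)$. Hence the index is
\[
\sum_\sigma(-1)^{\dim\sigma}\sum_{(g)\subset G_\sigma}\frac{\operatorname{tr}(g|L)}{|Z(g)|}
=\sum_\sigma(-1)^{\dim\sigma}\dim L^{G_\sigma}=\chi(X,L).
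\]

(2) For any $Spin^c$ structure, Clifford multiplication gives isomorphisms
\[
(\Lambda^0\oplus\Lambda^+)\otimes\C\cong S^+\otimes(S^+)^*,\qquad
\Lambda^1\otimes\C\cong S^-\otimes(S^+)^* .
\]
These identify the symbol of $d_A+(d_A^+)^*$ with that of the Dirac operator twisted by $(S^+)^*\otimes L$. For the canonical $Spin^c$ structure, $(S^+)^*=\C\oplus K$. This proves (2).

If the almost complex structure is defined only away from one regular point, then $(S^+)^*$ and $\C\oplus K$ agree away from that point. Their Chern characters differ by $-c_2(S^+)$, and this gives the correction term in Remark \ref{defect}.

(3) Take $L$ trivial in (2). The $Spin^c$ structures which define $D_{\C}$ and $D_K$ are conjugate, so the two indices are equal. Thus $1-b_1+b^+=2\ind D_{\C}$.
\end{proof}

\section*{Appendix B: Proof of Lemma \ref{lattice}}

For each $A$, put $w^A_0=0$ and $w^A_j=v^A_1+\dots+v^A_j$ for $1\le j\le m_A$. The intersection numbers and \eqref{adj} give
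\begin{gather}
c\cdot w^A_j=w^A_j\cdot w^A_j,\tag{B.1}\\
(w^A_k-w^A_j)\cdot(w^A_k-w^A_l)=1\qquad\text{for }j<k<l.\tag{B.2}
\end{gather}
Let $\Pi=\prod_A\{0,1,\dots,m_A\}$. For $t\in\Pi$, put
\[
c(t)=c-2\sum_Aw^A_{t_A}.
\]
By (B.1) and orthogonality, $c(t)$ is a characteristic vector of square $N+8$. Its coordinates are odd. So exactly one of them is $\pm3$, and all the others are $\pm1$. We call this coordinate \emph{large} at $t$. Its position and sign together form the \emph{colour} of $t$.

A \emph{box} is a subset $Q=\prod_AQ_A$ of $\Pi$ with $|Q_A|\ge2$ for all $A$. Given a box, let $o_A(i)$ be the difference between the largest and the smallest value of the $i$-th coordinate of $w^A_j$, for $j\in Q_A$. Put $o(i)=\sum_Ao_A(i)$. The function $c_i(t)$ is a sum of functions of the separate variables $t_A$. So its maximum and minimum on $Q$ differ by $2o(i)$. Consequently:
\begin{itemize}
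\item $o(i)\le3$;
\item if $o(i)\ge2$, then $i$ is large somewhere on $Q$;
\item if $o(i)=3$, then $c_i$ takes both of the values $3$ and $-3$ on $Q$.
\end{itemize}

Say that $A$ is \emph{active} on $Q$ if the colour, as a function on $Q$, depends on the variable $t_A$. This is equivalent to the existence of a coordinate $i$ with $o_A(i)>0$ which is large somewhere on $Q$. Indeed, changing $t_A$ changes the colour exactly when it changes the value of the large coordinate. We shall prove that at most four indices are active on $\Pi$.

\medskip
\noindent\textbf{Step 1.} \emph{If $|Q_A|=2$ for all $A$, then at most four indices are active on $Q$.}

Let $\Sigma$ be the set of coordinates which are large somewhere on $Q$. We claim that each $i\in\Sigma$ is large on at least a quarter of the points of $Q$. If $c_i$ depends on at most two variables, then each value that it takes is taken on at least a quarter of $Q$. Otherwise it depends on exactly three variables and $o(i)=3$. Then each of $3$ and $-3$ is taken on an eighth of $Q$. This proves the claim. Every point has exactly one large coordinate, so $|\Sigma|\le4$.

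Let $y_A$ be the difference of the two vectors $w^A_j$ with $j\in Q_A$. The vectors $y_A$ are mutually orthogonal. If $i\notin\Sigma$, then $o(i)\le1$, so at most one of them has a nonzero $i$-th coordinate. Hence their projections to $\R^\Sigma$ are also mutually orthogonal. The index $A$ is active exactly when the projection of $y_A$ is nonzero. So at most $|\Sigma|\le4$ indices are active.

\medskip
\noindent\textbf{Step 2.} \emph{If $|Q_A|\ge3$, then some element can be removed from $Q_A$ without changing the set of active indices.}

For $r\in Q_A$, let $F_r$ be the slice $\{t_A=r\}$ of $Q$. We identify all the slices with $\prod_{B\ne A}Q_B$. If two slices have the same colouring, remove one of them. So assume that the colourings are all different. Then $A$ stays active whichever element is removed.

Suppose that the assertion fails, and choose $r_1<r_2<r_3$ in $Q_A$. For $\nu=1,2,3$, removing $r_\nu$ makes some active index $B_\nu\ne A$ inactive. Thus the colour depends on $t_{B_\nu}$ on the slice $F_{r_\nu}$, and on no other slice. In particular, $B_1,B_2,B_3$ are distinct. Moreover:
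\begin{equation}
\text{a coordinate $i$ with $o_{B_\nu}(i)>0$ can be large only on $F_{r_\nu}$.}\tag{B.3}
\end{equation}

Since $B_\nu$ is active, there is a coordinate $i_\nu$ with $o_{B_\nu}(i_\nu)>0$ which is large somewhere. By (B.3), $o_A(i_\nu)>0$. Suppose that $o(i_\nu)=3$. Then the values $3$ and $-3$ would both occur, at the maximum and the minimum of $c_{i_\nu}$ on $Q$. These lie in different slices, contrary to (B.3). Therefore
\begin{equation}
o_A(i_\nu)=o_{B_\nu}(i_\nu)=1,\qquad o(i_\nu)=2 .\tag{B.4}
\end{equation}
So $c_{i_\nu}$ depends only on $t_A$ and $t_{B_\nu}$. Hence there is an element $s_\nu\in Q_{B_\nu}$ such that $i_\nu$ is large at every point with $t_A=r_\nu$ and $t_{B_\nu}=s_\nu$.

Put
\[
\Delta=w^A_{r_2}-w^A_{r_1},\qquad\Delta'=w^A_{r_2}-w^A_{r_3},\qquad I=\{i\mid o_{B_2}(i)>0\}.
\]
Let $i\in I$. By (B.3), $c_i$ takes only the values $\pm1$ on $F_{r_1}$ and on $F_{r_3}$. It is nonconstant on each of these slices, and its restrictions to them differ by a constant. So the two restrictions coincide. This means that $\Delta_i=\Delta'_i$ for all $i\in I$.

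Next, $\Delta_{i_2}\ne0$, because $i_2$ is large somewhere on $F_{r_2}$ and nowhere on $F_{r_1}$. Choose a difference $y$ of two vectors $w^{B_2}_j$, with $j\in Q_{B_2}$, such that $y_{i_2}\ne0$. Then $y$ is supported on $I$ and $y\cdot\Delta=0$. So $\Delta$ has a second nonzero coordinate in $I$. It follows that
\[
\sum_{i\in I}\Delta_i\Delta'_i=\sum_{i\in I}\Delta_i^2\ge2 .
\]

On the other hand, $\Delta\cdot\Delta'=1$ by (B.2). Hence $\Delta_i\Delta_i'<0$ for some coordinate $i$. For this $i$, the function $c_i$ is strictly monotone as $t_A$ runs through $r_1,r_2,r_3$. Thus $o_A(i)\ge2$. Also, whatever the values of the other variables, $i$ is large at $t_A=r_1$ or at $t_A=r_3$.

Choose the other variables so that $t_{B_1}=s_1$ and $t_{B_3}=s_3$. The large coordinate is then $i_1$ at $t_A=r_1$, and $i_3$ at $t_A=r_3$. So $i$ is $i_1$ or $i_3$. Since $o_A(i)\ge2$, this contradicts (B.4).

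\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.}

Starting from $\Pi$ and applying Step 2 repeatedly, we reach a box with all $|Q_A|=2$ and with the same active indices. By Step 1, at most four indices are active on $\Pi$.

Let $A$ be inactive on $\Pi$, and let $i\in U_A$. The vectors $w^A_j$ span $\Lambda_A$, so $o_A(i)>0$. Therefore $i$ is nowhere large. In particular $c_i=c_i(0)=\pm1$. Also $o(i)\le1$, so $o_B(i)=0$ for every $B\ne A$. That is, $i\notin U_B$. \qed

\end{document}
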